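\documentclass[letterpaper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Th}{\operatorname{Th}}

\title{Undecidability of the integers of radical and nilpotent towers.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define $\Z$ by a first-order formula in the ring of integers of $\Q(2^{1/2},2^{1/3},2^{1/4},\dots)$, and in that of every Galois extension of a number field with finitely generated nilpotent Galois group. These rings are therefore undecidable, and they remain so when finitely many primes are inverted.
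\end{abstract}
\maketitle

\section{Introduction}

An algebraic extension $L$ of $\Q$ is \emph{big} if every positive integer divides the degree of some number field contained in $L$. Write $\OO_L$ for its ring of integers, and $\Q^{\rm tr}$ for the field of all totally real numbers. Our subject is the following case of the questions asked by B. Mazur, K. Rubin and A. Shlapentokh in \cite[\S1]{MRS}.

\begin{problem}\label{prob}
For which big fields $L\not\subset\Q^{\rm tr}(i)$ is $\Z$ first-order definable in $\OO_L$, and for which is $\Th(\OO_L)$ undecidable?
\end{problem}

J. Robinson defined $\Z$ in every number field \cite{JR} and in the ring of totally real integers \cite{JR2}. On the other hand, L. van den Dries \cite{VD} proved that the ring of all algebraic integers is decidable. C. Martinez-Ranero, J. Utreras and C. R. Videla \cite{MUV} brought in the unit group. In the compositum of all quadratic fields a fixed power of every unit is real, and from this they obtained a definable set lying between $\mathbb N$ and the totally real integers. C. Springer extended their method to other subfields of $\Q^{\rm tr}(i)$ \cite{Sp1,Sp2}, and recently defined $\Z$ in the ring of all cyclotomic integers \cite{Sp3}. All abelian extensions of $\Q$ are now covered \cite{MRS2}. Outside $\Q^{\rm tr}(i)$, the strongest general result is the theorem of \cite{MRS} that $\Z$ is definable in $\OO_L$ whenever $L$ is not big. A different method applies when some abelian variety has a finitely generated infinite group of points over $L$; see \cite{MRS3}.

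Two natural test cases for Problem \ref{prob} are the field $\Q(2^{1/\infty})$ generated by the positive roots of $2$, and the compositum, over all primes $p$, of all $\Z_p$-extensions of an imaginary quadratic field. Both are big, and neither lies in $\Q^{\rm tr}(i)$. As far as we know, the decision problem for their rings of integers has been open.

Let $\ell$ be a prime. An algebraic extension is \emph{$\ell$-finite} if the powers of $\ell$ dividing the degrees of its finite subextensions are bounded. We call $L$ \emph{$\ell$-analytic} if there is a Galois extension $\Omega$ of a number field $K$ such that $\Gal(\Omega/K)$ is an $\ell$-adic Lie group, only finitely many primes ramify in $\Omega/K$, and $L\Omega/\Omega$ is $\ell$-finite. Our result is the following.

\begin{mainthm}
If $L$ is $\ell$-analytic and $N\geq1$ is prime to $\ell$, then $\Z$ is first-order definable without parameters in $\OO_L[1/N]$, hence $\Th(\OO_L[1/N])$ is undecidable. The conclusion holds for every $N\geq1$ when
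\begin{enumerate}[\rm (i)]
\item $L$ is a Galois extension of a number field, with nilpotent and topologically finitely generated Galois group; or
\item $L$ is generated over a number field $K\subset\mathbb R$ by the positive $n$-th roots, for all $n\geq1$, of finitely many positive elements of $K$.
\end{enumerate}
\end{mainthm}

This settles both test cases, and more generally the compositum of all $\Z_p$-extensions of any number field. Taking $\Omega=\Q$ and $N=1$ recovers the theorem of \cite{MRS}, though not the uniformity of its formula. The stability under inverting primes is in contrast with $\Q^{\rm tr}(i)$, whose ring of integers is undecidable but becomes decidable when one prime is inverted (see \cite[Theorem 10.7]{Da} and \cite[\S1]{Sp2}).

Our argument resembles that of \cite{MUV}: the units satisfy a relation, and the relation confines a definable set containing $\Z$ to the totally real numbers. In \cite{MUV} the relation comes from complex conjugation. Here it is an $\ell$-adic linear form vanishing on the logarithms of all units of $L$, built from a norm-compatible family of $\Z_\ell$-extensions. Producing such families from an Euler characteristic is a familiar idea in Iwasawa theory. The definable set is the ring introduced in \cite{MRS}. We bound it with M. Waldschmidt's theorem on matrices of logarithms, much as one bounds the defect in Leopoldt's conjecture.

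\section{Undecidability}

All fields denoted by Roman letters or by $\Omega$ lie in a fixed algebraic closure of $\Q$. \emph{Definable} means first-order definable in the language of rings, with parameters allowed until the last step. Fix a prime $\ell$ and an integer $N\geq1$ prime to $\ell$, and put
$$A_F=\OO_F[1/N],\qquad F_\ell=F\otimes\Q_\ell,\qquad \OO_{F,\ell}=\OO_F\otimes\Z_\ell .$$
Thus $A_F\subset\OO_{F,\ell}$. When $F$ has infinite degree, these rings are the unions of the corresponding rings for its finite subfields; no completion is taken.

The $\ell$-adic logarithm $\log\colon\OO_{F,\ell}^\times\to F_\ell$ is a homomorphism, is compatible with field extensions, and turns norms into traces. Every element of $\OO_{F,\ell}^\times$ has a power in $1+\ell^2\OO_{F,\ell}$. For $n\geq2$, the logarithm maps $1+\ell^n\OO_{F,\ell}$ isomorphically onto $\ell^n\OO_{F,\ell}$, with inverse $\exp$, and
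\begin{equation}\label{log}
\log(1+z)\equiv z \pmod{\ell^{2n-1}\OO_{F,\ell}}\qquad\text{for } z\in\ell^n\OO_{F,\ell}.
\end{equation}

We need two remarks on $\ell$-finiteness.
\begin{enumerate}[\rm (a)]
\item If $E/F$ is $\ell$-finite and $F'/F$ is finite or Galois, then $EF'/F'$ is $\ell$-finite. Indeed, for a finite extension $E_1/F$, the degree $[E_1F':F']$ divides $[F':F]!\,[E_1:F]$ in the first case and $[E_1:F]$ in the second.
\item If $\Omega/K$ is Galois and $K\subset L$, then $L\Omega/\Omega$ is $\ell$-finite if and only if $L/(L\cap\Omega)$ is. This is because $L$ and $\Omega$ are linearly disjoint over $L\cap\Omega$.
\end{enumerate}

The proof rests on two known theorems. The first is due to I. R. Shafarevich (see \cite[Theorems 11.5 and 11.8]{Ko}).

\begin{thm}\label{shaf}
Let $K$ be a number field with $r_2$ complex places, and let $S$ be a finite set of finite primes containing those above $\ell$. Let $\GG$ be the Galois group of the maximal pro-$\ell$ extension of $K$ which is unramified outside $S$ and in which the real places stay real. Then $\GG$ has a finite pro-$\ell$ presentation with $d$ generators and $r$ relations, where $d-r\geq r_2+1$.
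\end{thm}

The second is a special case of the $\ell$-adic theorem of M. Waldschmidt and D. Masser (see \cite{Wa}, and \cite{Das} for an exposition).

\begin{thm}\label{wald}
Let $\alpha_{ij}$, for $1\leq i\leq t$ and $1\leq j\leq m$, be multiplicatively independent algebraic numbers which are units in $\overline{\Q}_\ell$. Then the matrix $(\log\alpha_{ij})$ has rank at least $tm/(t+m)$.
\end{thm}

We begin by noting that finite extensions do no harm.

\begin{lemma}\label{finite}
If $L$ is a number field, then $\Z$ is definable in $A_L$. For arbitrary $L$, if $L'/L$ is finite and $\Z$ is definable in $A_{L'}$, then $\Z$ is definable in $A_L$.
\end{lemma}
\begin{proof}
The ring $A_L$ interprets its field of fractions $L$, so the first claim follows from \cite{JR}. For the second, a basis of $L'/L$ containing $1$ gives an interpretation of $L'$ in which the inclusion of $L$ is definable. The subring $A_{L'}$ consists of the elements whose characteristic polynomial over $L$ has coefficients in $A_L$. So it is interpreted too, and a definition of $\Z$ in it pulls back to $A_L$.
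\end{proof}

By an \emph{annihilator} of $L$ we mean a non-zero $\Q_\ell$-linear map $\lambda\colon L_\ell\to\Q_\ell$ which is bounded on $\OO_{L,\ell}$ and satisfies $\lambda(\log u)=0$ for all $u\in A_L^\times$. In the setting of \cite{MUV}, with $N=1$, every bounded non-zero form that changes sign under complex conjugation is an annihilator. The next three lemmas supply annihilators in our setting.

\begin{lemma}\label{cocycle}
Let $\GG$ be a pro-$\ell$ group with $d$ generators and $r$ relations. Let $\DD_1,\dots,\DD_s$ be closed subgroups, each generated by two elements, and assume $d-r-2s\geq2$. Let $G$ be a quotient of $\GG$ which is an $\ell$-adic Lie group, and let $H$ be a closed subgroup of $G$. Put $V_U=\Z_\ell[G/U]$ for each open subgroup $U\supset H$, and $V=\varprojlim V_U$. Then there is a continuous cocycle $f\colon\GG\to V$ which vanishes on every $\DD_j$ and whose image in some $V_U$ is not a coboundary.
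\end{lemma}
\begin{proof}
Let $\Lambda$ be the image of $\Z_\ell[[G]]$ in $\operatorname{End}(V)$. By M. Lazard's theorem \cite[V.2.2.4]{La}, $\Lambda$ is left and right Noetherian. It acts on each $V_U$, and its image in $\operatorname{End}(V_U\otimes\Q_\ell)$ spans a quotient of the group algebra over $\Q_\ell$ of a finite group, which is semisimple. A nilpotent ideal of $\Lambda$ therefore kills every $V_U$, and so it is zero. By A. Goldie's theorem \cite[2.3.6]{MR}, $\Lambda$ has a two-sided ring of fractions $\Sigma$ which is semisimple Artinian.

Let $\mathcal F$ be the free pro-$\ell$ group on the generators $g_1,\dots,g_d$ of $\GG$. For a column $v\in V^d$, the Fox derivatives give a continuous cocycle
$$f_v\colon\mathcal F\to V,\qquad f_v(g)=\sum_{i=1}^d\frac{\partial g}{\partial g_i}\,v_i,$$
with $f_v(g_i)=v_i$. Let $B$ be the $(r+2s)\times d$ matrix over $\Lambda$ whose rows are the Fox derivatives of the $r$ relators and of lifts of the $2s$ generators of the $\DD_j$. If $Bv=0$, then $f_v$ descends to $\GG$, since the relators act trivially on $V$, and it vanishes on each $\DD_j$. Let $\gamma\in\Lambda^d$ be the column with entries $g_i-1$. If the image of $f_v$ in $V_U$ is a coboundary, then the image of $v$ in $V_U^d$ lies in $\gamma V_U$.

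Let $e\geq 1$ be the length of $\Sigma$ as a right module over itself. The kernel of $B$ on $\Sigma^d$ has length at least $(d-r-2s)e\geq2e$, while $\gamma\Sigma$ has length at most $e$. So there is a column $k\in\Sigma^d$ with $Bk=0$ and $k\notin\gamma\Sigma$. By semisimplicity there is a row $b$ over $\Sigma$ with $b\gamma=0$ and $bk\neq0$. Multiplying $k$ on the right and $b$ on the left by common denominators, we may assume that both have entries in $\Lambda$.

As $\Lambda$ acts faithfully on $V$, there are $w\in V$ and $U$ such that $bkw$ has non-zero image in $V_U$. Take $v=kw$. Then $Bv=0$. The image of $v$ in $V_U^d$ is not killed by $b$, so it does not lie in $\gamma V_U$. Thus $f=f_v$ has the required properties.
\end{proof}

\begin{lemma}\label{annih}
Let $K\subset L$ be a number field with $r_2$ complex places and $s$ primes dividing $N$, where $r_2>2s$. Let $\Omega/K$ be a Galois extension whose group is a pro-$\ell$ Lie group, in which only finitely many primes ramify and the real places stay real. If $L\Omega/\Omega$ is $\ell$-finite, then $L$ has an annihilator.
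\end{lemma}
\begin{proof}
Let $S$ consist of the primes above $\ell$ and those ramified in $\Omega$, and let $\GG$ be as in Theorem \ref{shaf}. Then $G=\Gal(\Omega/K)$ is a quotient of $\GG$. Choose decomposition groups $\DD_1,\dots,\DD_s\subset\GG$ for the primes dividing $N$. These primes are tamely ramified, so each $\DD_j$ is generated by two elements. Put $L_0=L\cap\Omega$ and $H=\Gal(\Omega/L_0)$. Since $d-r-2s\geq r_2+1-2s\geq2$, Lemma \ref{cocycle} gives a cocycle $f$.

The open subgroups $U\supset H$ correspond to the number fields $F$ with $K\subset F\subset L_0$. Write $\GG_F$ for the preimage of $U$ in $\GG$. Shapiro's lemma identifies $H^1(\GG,V_U)$ with $\operatorname{Hom}_{\rm cont}(\GG_F,\Z_\ell)$, by restricting a cocycle to $\GG_F$ and taking the coefficient of the trivial coset. Under this identification the projections $V_{U'}\to V_U$ induce corestriction \cite[Chapter I, \S\S5--6]{NSW}. So $f$ gives characters $\chi_F\colon\GG_F\to\Z_\ell$, compatible under corestriction and not all zero.

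Each $\chi_F$ vanishes on the decomposition groups of the primes of $F$ dividing $N$. Indeed, such a group is $\GG_F\cap\sigma\DD_j\sigma^{-1}$ for some $\sigma\in\GG$ and some $j$. On it we have $f(g)=(1-g)f(\sigma)$, and the coefficient of the trivial coset is zero because $g$ fixes that coset.

Composing with the reciprocity maps, we get continuous homomorphisms $\psi_F$ from the id\`ele groups to $\Z_\ell$, trivial on $F^\times$. Corestriction of characters is composition with the transfer, and the transfer corresponds to inclusion of id\`ele groups. Hence $\psi_{F'}$ extends $\psi_F$ whenever $F\subset F'$. Since $\Z_\ell$ is a torsion-free pro-$\ell$ group, $\psi_F$ is trivial at the archimedean places and on the local units at primes not above $\ell$. It is also trivial on $F_w^\times$ for $w\mid N$. It follows that the restriction of $\psi_F$ to $\OO_{F,\ell}^\times$ kills $A_F^\times$. If $\chi_F\neq0$, this restriction is non-zero, for otherwise $\psi_F$ would factor through the finite class group of $F$.

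For $y\in\OO_{F,\ell}$ put $\lambda_0(y)=\ell^{-2}\psi_F(\exp(\ell^2y))$. These maps are $\Z_\ell$-linear and compatible, so they define a $\Q_\ell$-linear form $\lambda_0$ on $(L_0)_\ell$ with $\lambda_0(\OO_{L_0,\ell})\subset\ell^{-2}\Z_\ell$. We have $\lambda_0(\log u)=\psi_F(u)$ for $u\in1+\ell^2\OO_{F,\ell}$, and hence for all $u\in\OO_{F,\ell}^\times$. Therefore $\lambda_0$ is an annihilator of $L_0$.

Finally, let $T\colon L_\ell\to(L_0)_\ell$ be the normalised trace, equal to $[E:L_0]^{-1}\operatorname{Tr}_{E/L_0}$ on $E_\ell$ for each finite subextension $E$ of $L/L_0$. It is the identity on $(L_0)_\ell$. By remark (b), $L/L_0$ is $\ell$-finite, so $T(\OO_{L,\ell})\subset\ell^{-c}\OO_{L_0,\ell}$ for some $c$. For $u\in A_E^\times$ we have $T(\log u)=[E:L_0]^{-1}\log \mathrm N_{E/L_0}(u)$, and this norm lies in $A_{L_0}^\times$. So $\lambda_0\circ T$ is an annihilator of $L$.
\end{proof}

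\begin{lemma}\label{enlarge}
Every $\ell$-analytic field $L$ has a finite extension $L'$ which is $\ell$-analytic and has an annihilator. If $L$ is totally real, then $L'$ can be chosen with a real embedding.
\end{lemma}
\begin{proof}
Let $\Omega$ be as in the definition of $\ell$-analytic. Its Galois closure over $\Q$ is a compositum of finitely many conjugates of $\Omega$. So it is finitely ramified, and its Galois group has an open subgroup that embeds as a closed subgroup in a finite product of $\ell$-adic Lie groups. By remark (a) we may replace $\Omega$ by this closure, and assume that $\Omega/\Q$ is Galois. If $L$ is totally real, we further replace $\Omega$ by $\Omega\cap\Q^{\rm tr}$. This does not change $L\cap\Omega$, so $L\Omega/\Omega$ remains $\ell$-finite by remark (b).

Let $K_0$ be the fixed field of an open pro-$\ell$ subgroup of $\Gal(\Omega/\Q)$. Put $K_1=K_0(\sqrt[3]2)$ if $L$ is totally real, and $K_1=K_0(i)$ otherwise. In both cases $K_1$ has a complex place. Let $K$ be the compositum of $K_1$ with the $n$-th layer of the cyclotomic $\Z_\ell$-extension of $\Q$. As $n$ grows, the number $s$ of primes of $K$ dividing $N$ stays bounded, while the number $r_2$ of complex places tends to infinity. Fix $n$ with $r_2>2s$, and put $L'=LK$.

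The group of $\Omega K/K$ is a closed subgroup of $\Gal(\Omega/K_0)$, and the extension is finitely ramified. The real places stay real in it, because either $\Omega$ is totally real or $K$ has no real place. By remark (a), $L'\Omega/\Omega K$ is $\ell$-finite. Hence $L'$ is $\ell$-analytic, and Lemma \ref{annih} applies to it. If $L$ is totally real, then $L'$ is obtained by adjoining $\sqrt[3]2$ to a totally real field, so it has a real embedding.
\end{proof}

It remains to turn an annihilator into a definition. The following lemma says that the logarithms of units cannot all lie in a proper subspace over a large subfield, unless that subfield is totally real.

\begin{lemma}\label{span}
Let $M\subset L$ have infinite degree over $\Q$. Assume that $M$ is not totally real, or that $L$ has a real embedding. Then for every number field $E_0\subset L$ there is a number field $F\subset M$ such that, for $E=FE_0$, the set $\log\OO_E^\times$ generates $E_\ell$ as an $F_\ell$-module.
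\end{lemma}
\begin{proof}
Let $\widetilde E_0$ be the Galois closure of $E_0$ over $\Q$. Put $\Gamma=\Gal(\widetilde E_0/M\cap\widetilde E_0)$, let $\Gamma'\subset\Gamma$ be the subgroup fixing $E_0$, and let $t=[\Gamma:\Gamma']$. Choose a number field $F_1$ with $M\cap\widetilde E_0\subset F_1\subset M$, which is not totally real if $M$ is not. For any number field $F$ with $F_1\subset F\subset M$, put $E=FE_0$ and $\widetilde E=F\widetilde E_0$. Then $\Gal(\widetilde E/F)=\Gamma$ and $\Gal(\widetilde E/E)=\Gamma'$. In particular $[E:F]=t$ and $E=F\otimes_{F_1}F_1E_0$.

Some archimedean place $v$ of $F_1$ has a place of $F_1E_0$ above it with local degree one: take a complex place of $F_1$, or the restriction of a real embedding of $L$. By base change, every place $w$ of $F$ above $v$ has a place of $E$ above it with local degree one. This means that a decomposition group $\Gamma_w$ of $w$ in $\Gamma$ can be chosen inside $\Gamma'$. There are at least $[F:F_1]/2$ such places $w$. Put $m=t^2$, and choose $F$ so large that there are at least $m+1$ of them.

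By the equivariant form of Dirichlet's unit theorem \cite[Chapter I, \S4]{Ta}, there is an isomorphism of $\Q[\Gamma]$-modules
$$(\OO_{\widetilde E}^\times\otimes\Q)\oplus\Q\;\cong\;\bigoplus_{w\mid\infty}\Q[\Gamma/\Gamma_w],$$
where $w$ runs over the archimedean places of $F$. When $\Gamma_w\subset\Gamma'$, the corresponding summand contains $\Q[\Gamma/\Gamma']$. Comparing multiplicities, we see that $\OO_{\widetilde E}^\times\otimes\Q$ contains $\Q[\Gamma/\Gamma']^m$. Take the trivial coset in each of the $m$ copies, and pass to suitable powers. This gives $\varepsilon_1,\dots,\varepsilon_m\in\OO_E^\times$ such that the $tm$ numbers $\sigma_i(\varepsilon_j)$ are multiplicatively independent, where $\sigma_1,\dots,\sigma_t$ represent $\Gamma/\Gamma'$.

After extending scalars to $\overline\Q_\ell$, the $F_\ell$-module $E_\ell$ becomes a product of copies of $\overline\Q_\ell^{\,t}$, one for each embedding $\varphi\colon F\to\overline\Q_\ell$. Extend $\varphi$ to $\widetilde E$. The images of the $\log\varepsilon_j$ in the copy indexed by $\varphi$ are the columns of the matrix $(\log\varphi\sigma_i(\varepsilon_j))$. By Theorem \ref{wald} its rank is at least $tm/(t+m)$, which exceeds $t-1$ because $m>t(t-1)$. So the columns span each copy, and the $\log\varepsilon_j$ generate $E_\ell$ over $F_\ell$.
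\end{proof}

Our next lemma plays the part of the definable totally real set of \cite{MUV}.

\begin{lemma}\label{subring}
Suppose that $L$ has an annihilator. Then there is a subfield $M\subset L$ such that $A_M$ is definable in $A_L$, and $M$ is either a number field or totally real. If $L$ has a real embedding, then $M$ is a number field.
\end{lemma}
\begin{proof}
As in \cite[\S2]{MRS}, let $W$ be the set of $x\in A_L$ such that
$$\forall\varepsilon\in A_L^\times\ \ \exists\delta\in A_L^\times\qquad \delta-1\equiv x(\varepsilon-1)\pmod{(\varepsilon-1)^2A_L}.$$
This definable set is a subring; we recall the argument. The elements $\pm1$ are witnessed by $\delta=\varepsilon^{\pm1}$. Let $x,x'\in W$, and let $\delta$ witness $x$ at $\varepsilon$. If $\delta'$ witnesses $x'$ at $\varepsilon$, then $\delta\delta'$ witnesses $x+x'$ at $\varepsilon$. If $\delta''$ witnesses $x'$ at $\delta$, then $\delta''$ witnesses $xx'$ at $\varepsilon$.

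Let $M=\Q\cdot W$, which is the field of fractions of $W$. Then
$$A_M=\{x\in A_L\colon\exists y,z\in W\ (y\neq0\wedge xy=z)\},$$
so $A_M$ is definable in $A_L$.

Let $\lambda$ be an annihilator of $L$. We claim that
\begin{equation}\label{kill}
\lambda(x\log\varepsilon)=0\qquad\text{for all }x\in M\text{ and }\varepsilon\in A_L^\times.
\end{equation}
By linearity we may assume that $x\in W$ and $\varepsilon\in1+\ell^2\OO_{L,\ell}$. For $k\geq1$ put $\varepsilon_k=\varepsilon^{\ell^k}\in1+\ell^{k+2}\OO_{L,\ell}$, and let $\delta$ witness $x$ at $\varepsilon_k$. Then $\delta\in1+\ell^{k+2}\OO_{L,\ell}$, and \eqref{log} gives
$$\log\delta\equiv\delta-1\equiv x(\varepsilon_k-1)\equiv\ell^kx\log\varepsilon\pmod{\ell^{2k+3}\OO_{L,\ell}}.$$
Since $\lambda(\log\delta)=0$, we get $\lambda(x\log\varepsilon)\in\ell^{k+3}\lambda(\OO_{L,\ell})$. The set $\lambda(\OO_{L,\ell})$ is bounded and $k$ is arbitrary, so \eqref{kill} follows.

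Choose a number field $E_0\subset L$ such that $\lambda$ is non-zero on $(E_0)_\ell$. If the hypotheses of Lemma \ref{span} held for $M$, then \eqref{kill} would force $\lambda$ to vanish on $E_\ell\supset(E_0)_\ell$. So either $M$ is a number field, or $M$ is totally real and $L$ has no real embedding.
\end{proof}

Before concluding we check the two families of examples.

\begin{lemma}\label{examples}
The fields in {\rm(i)} and {\rm(ii)} of the Main Theorem are $\ell$-analytic for every prime $\ell$.
\end{lemma}
\begin{proof}
(i) The Galois group is the product of its Sylow subgroups. Let $\Omega\subset L$ be the fixed field of the product of those for primes other than $\ell$. Then $L/\Omega$ is $\ell$-finite. The group of $\Omega$ over the base field is a finitely generated nilpotent pro-$\ell$ group. It has finite rank, so it is an $\ell$-adic Lie group and has a torsion-free open subgroup $G$ (see \cite{DDMS}). Let $K'$ be the fixed field of $G$.

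Consider a prime of $K'$ not above $\ell$, of norm $q$. Its inertia group in $G$ is topologically generated by an element $\tau$, and $\phi\tau\phi^{-1}=\tau^q$ for a Frobenius element $\phi$. Suppose that $\tau\neq1$. Let $(Z_j)$ be the upper central series of $G$, and choose $j$ with $\tau\in Z_j\setminus Z_{j-1}$. Then $\tau^{q-1}=\phi\tau\phi^{-1}\tau^{-1}\in Z_{j-1}$. This is impossible, since the upper central quotients of a torsion-free nilpotent group are torsion-free. So $\Omega/K'$ is unramified at all finite primes not above $\ell$.

(ii) Let $a_1,\dots,a_k$ be the given elements, and let $\Omega$ be generated over $K$ by all their roots of $\ell$-power order. The group of $\Omega/K$ is a closed subgroup of $\Z_\ell^k\rtimes\Z_\ell^\times$. Only the primes above $\ell$, and those at which some $a_j$ is not a unit, can be ramified finite primes. We have $L\Omega=L_1\Omega$, where $L_1$ is generated over $K$ by the positive $n$-th roots of the $a_j$ with $\ell\nmid n$.

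The field $L_1$ is reached from $K$ by steps $F(b^{1/p})/F$, with $F\subset\mathbb R$, $b>0$ and $p\neq\ell$ prime. If $b$ is a $p$-th power in $F$, such a step is trivial, and otherwise it has degree $p$. Hence $L_1/K$ is $\ell$-finite, and so is $L\Omega/\Omega$ by remark (a).
\end{proof}

We can now put the pieces together.

\begin{mainthm}
If $L$ is $\ell$-analytic and $N\geq1$ is prime to $\ell$, then $\Z$ is definable without parameters in $\OO_L[1/N]$, and $\Th(\OO_L[1/N])$ is undecidable. For the fields in {\rm(i)} and {\rm(ii)} this holds for every $N\geq1$.
\end{mainthm}
\begin{proof}
Assume first that $L$ is totally real. By Lemma \ref{enlarge}, it has a finite extension $L'$ with an annihilator and a real embedding. By Lemma \ref{subring}, there is a number field $M$ such that $A_M$ is definable in $A_{L'}$. By Lemma \ref{finite}, $\Z$ is definable in $A_M$, hence in $A_{L'}$, hence in $A_L$.

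In general, Lemmas \ref{enlarge} and \ref{subring} give a finite $\ell$-analytic extension $L'$ of $L$ and a subfield $M\subset L'$ such that $A_M$ is definable in $A_{L'}$ and $M$ is a number field or totally real. A subfield of an $\ell$-analytic field is $\ell$-analytic, with the same $\Omega$. So $\Z$ is definable in $A_M$, by Lemma \ref{finite} or by the first paragraph. As before, it is then definable in $A_L$.

Let $\theta(x;\bar c)$ define $\Z$ in $A_L$. We remove the parameters by J. Robinson's device of quantifying over inductive sets. The formula
$$\forall\bar z\,\Big[\Big(\theta(0;\bar z)\wedge\forall y\,\big(\theta(y;\bar z)\leftrightarrow\theta(y+1;\bar z)\big)\Big)\rightarrow\theta(x;\bar z)\Big]$$
defines an intersection of sets which all contain $\Z$, and one of them is $\Z$. So it defines $\Z$, and $\Th(A_L)$ is undecidable because $\Th(\Z)$ is. For the last assertion, choose $\ell\nmid N$ and apply Lemma \ref{examples}.
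\end{proof}

Problem \ref{prob} remains open in general. Lemma \ref{annih} uses both finite ramification and the Lie hypothesis, so our argument does not reach the maximal abelian extension of an imaginary quadratic field, or the maximal extension of $\Q$ unramified outside a finite set. It also leaves open the theories of the two test fields themselves, and the existential theories of their rings of integers.

\end{document}
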